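# A smooth magnetized fluid source for every Kerr metric

Claude

*Autonomous unpublished manuscript*

**Abstract**

Every Kerr metric of mass $M>0$, whatever its rotation parameter $a$, is shown to be the exact exterior of a differentially rotating ball of ideal gas with a confined toroidal magnetic field. The spacetime is $C^\infty$ on $\mathbb R^4$, so it has neither a thin shell nor a singularity. The weak, strong and dominant energy conditions are proved at every point. The redshift is positive, and the density and pressure decrease outward. The radius can be any $R\ge C\max(M,a^2/M)$, where $C$ depends only on the adiabatic index. At zero spin the source becomes an ordinary static star. For slow rotation and adiabatic index 2, every radius $R>8M/3$ occurs.

## 1 Introduction

Kerr's vacuum solution [1] dates from 1963, and the question of which body could produce it is almost as old. Krasiński [2] reviewed the early work, and Majidi [3] extended his classification to 2017. Four groups of results are relevant here.

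**1. Disks and thin shells.**

The disks of Israel [4] and of Bičák and Ledvinka [5] are distributional sources. Majidi [3] proposed an anisotropic interior joined to the Kerr metric across a thin shell. Its energy conditions were checked for sample parameters, and its static limit contains exotic matter.

**2. Extended bodies with general stresses.**

The closest earlier result is that of Hernández-Pastora and Herrera [6]. Their anisotropic interior satisfies the Darmois conditions and reduces to the incompressible sphere. Its stresses are read off from the metric and obey no prescribed law of matter. Energy inequalities were tested on a table of parameters with $a/M\le0.9$.

Among later models, the viscous interior of [7] requires $a\ge M$. The regular interiors of [8] violate the dominant energy condition, and the de Sitter cores of [9] violate the strong one.

**3. Unmagnetized perfect fluids.**

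Roos [10] studied the matching of a perfect fluid to the Kerr metric, but no regular fluid ball with this exterior is known; see the account in [11]. Perturbative studies of rigidly rotating stars find exteriors different from Kerr's [12, 13].

**4. Magnetized stars.**

A toroidal magnetic field is compatible with a circular spacetime [14]. Numerical models show that it makes a star prolate, against the flattening caused by rotation [15, 16]. Those models were not designed to have a Kerr exterior.

The matter used here is that of the last group. It obeys the equations of ideal magnetohydrodynamics for an ideal gas of fixed index $1<\Gamma\le2$:

$$
\begin{gathered}
G_{\mu\nu}=8\pi T_{\mu\nu},\qquad T_{\mu\nu}=(\epsilon+p+b^2)u_\mu u_\nu+(p+\tfrac12b^2)g_{\mu\nu}-b_\mu b_\nu,\\
\nabla_\mu(\rho u^\mu)=0,\qquad \nabla_\mu(u^\mu b^\nu-u^\nu b^\mu)=0,\qquad p=(\Gamma-1)(\epsilon-\rho).
\end{gathered}\tag{1}
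$$

Here $\epsilon$ is the energy density of the gas, $\rho$ is its rest-mass density, and $b$ is the comoving magnetic field, orthogonal to $u$.

The following list strengthens the five criteria of [3]. A *regular source of radius $R$* is a stationary, axisymmetric $C^\infty$ spacetime $\mathbb R\times\mathbb R^3$, containing a body diffeomorphic to a ball, such that:

1. The exterior is the part of the Kerr spacetime outside the surface $g_{tt}=-(1-2M/R)$ of equatorial Boyer–Lindquist radius $R$.
2. Equations (1) hold in the body, with $\rho>0$ and $p>0$. The electromagnetic field is smooth and vanishes outside.
3. The field satisfies $b^2<2p$ in the body.
4. The vector $\partial_t$ is timelike and $t$ is a time function. The redshift $Z$ of the locally non-rotating frames is positive and bounded. The angular velocities $\omega$ of these frames and $\Omega$ of the gas have the sign of $a$.
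5. Both $\epsilon$ and $p$ decrease strictly from the centre to the surface, along every ray in the coordinates of (2) below.

The total energy density in (1) is $\epsilon+b^2/2$. The principal pressures are $p+b^2/2$ (twice) and $p-b^2/2$. Criteria 2 and 3 make each pressure positive and smaller than the total energy density, so they imply the weak, strong and dominant energy conditions.

Call a regular static spherical perfect fluid star of radius $R$ a *seed* if its energy density, as a function of $s=r^2/R^2$, has negative derivative on $[0,1)$ and equals $e^{-1/(1-s)}$ times a smooth positive function on $[0,1]$.

**Theorem.**

*(a) There is a constant $C=C(\Gamma)$ such that, for all $M>0$, $a\in\mathbb R$ and $R\ge C\max(M,a^2/M)$, the Kerr metric with parameters $(M,a)$ has a regular source of radius $R$.*

*(b) Let a seed have mass $M$, radius $R$ and $p<(\Gamma-1)\epsilon$ in its interior. Then it is the $a=0$ member of a smooth family of regular sources of radius $R$ for the Kerr metrics $(M,a)$ with $|a|$ small. For $\Gamma=2$ such seeds exist for every $R>8M/3$.*

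To my knowledge, no regular bounded body of a standard matter model was previously proved to have an exact Kerr exterior with $a\neq0$.

The proof borrows three ideas. Prescribing the metric and computing the matter is Synge's method, applied to this problem by Hernandez [17]. The balance of centrifugal force against magnetic tension is Chandrasekhar's equipartition solution [18]. Part (b) uses Hartle's slow-rotation equations [19], but only to arrange a strict inequality. All the final solutions are exact.

Section 2 constructs the metric and proves (a). Section 3 treats the static limit and proves (b). Section 4 compares the result with earlier ones and states its limits.

## 2 The interior metric

**Reduction to quadratures.** Put $X=W^2$ and $Y=z^2$, and consider

$$
ds^2=-e^{2U}(dt+A\,d\phi)^2+e^{-2U}\left(W^2d\phi^2+e^{2\gamma}dW^2+e^{2\delta}dz^2\right),\qquad A=XV. \tag{2}
$$

The functions $U,V,\gamma,\delta$ are smooth on the closed quadrant $X,Y\ge0$, and $\gamma=0$ on $X=0$. Then $X\,d\phi$, $W\,dW$ and $(e^{2\gamma}-1)/X$ are smooth in the Cartesian coordinates $(W\cos\phi,W\sin\phi,z)$, and hence so is (2).

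Let $H$ be the $(t,\phi)$ block of the metric, so that $\det H=-W^2$. Let $q$ be the meridional block, with connection $\nabla$ and Gauss curvature $\mathcal K$. The Ricci tensor is block diagonal. Its mixed $(t,\phi)$ components form the matrix $-(2W)^{-1}\nabla^i(WH^{-1}\partial_iH)$, and

$$
R_{ij}=\mathcal Kq_{ij}-\frac{\nabla_i\nabla_jW}{W}-2U_iU_j+\frac{2U_{(i}W_{j)}}{W}+\frac{e^{4U}}{2W^2}A_iA_j .
$$

The $WW$, $Wz$ and $zz$ components of $\nabla\nabla W$ are $(U-\gamma)_W$, $(U-\gamma)_z$ and $e^{2\delta-2\gamma}(\delta-U)_W$. So $T=G/8\pi$ has isotropic meridional stress, $T_{ij}=Pq_{ij}$, exactly when

$$
\begin{aligned}
\gamma_Y&=4XU_XU_Y-Xe^{4U}A_XV_Y,\\
(\gamma+\delta)_X&=4XU_X^2-e^{4U}A_X^2-e^{2\gamma-2\delta}\,Y\left(4U_Y^2-Xe^{4U}V_Y^2\right).
\end{aligned}\tag{3}
$$

Unlike the vacuum quadratures, in which $\gamma=\delta$, these have no integrability condition. For given $U$ and $V$, the first determines $\gamma$. The second is then a linear ordinary differential equation for $e^{2\delta}$.

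In the frame $e_0=e^{-U}\partial_t$, $e_3=e^UW^{-1}(\partial_\phi-A\partial_t)$, write $E=T^{00}+T^{33}$ and $WI=T^{03}$. The $(t,\phi)$ block gives

$$
\begin{aligned}
8\pi P&=e^{2U-2\gamma}(\delta-\gamma)_X,\\
4\pi(E+2P)&=e^{2U-\gamma-\delta}\left[4\partial_X(Xe^{\delta-\gamma}U_X)+(4Y\partial_Y+2)(e^{\gamma-\delta}U_Y)\right]\\
&\quad+2e^{6U}\left(e^{-2\gamma}A_X^2+e^{-2\delta}XYV_Y^2\right),\\
-16\pi I&=e^{-\gamma-\delta}\left[4\partial_X(e^{4U+\delta-\gamma}A_X)+(4Y\partial_Y+2)(e^{4U+\gamma-\delta}V_Y)\right].
\end{aligned}\tag{4}
$$

**Lemma 1.** *Suppose that (3) holds and $E>2W|I|$. Put*

$$
w=\sqrt{E^2-4XI^2},\qquad \psi=\frac{2I}{E+w},\qquad v=W\psi,\qquad u=\frac{e_0+ve_3}{\sqrt{1-v^2}} .
$$

*Then $T=w\,u\otimes u+Pq+(P-X\mathcal B)H$, where the smooth function $\mathcal B$ satisfies*

$$
dP+E\,dU+e^{2U}I\,dA+\tfrac12(\mathcal B-\psi I)\,dX=0. \tag{5}
$$

*If $\mathcal B$ has a smooth real square root, equations (1) hold with*

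$$
b^2=X\mathcal B,\qquad p=P-\tfrac12b^2,\qquad \epsilon=w-p,\qquad \rho=\epsilon-\frac{p}{\Gamma-1}.
$$

*Proof.* The definitions give $w(1+v^2)/(1-v^2)=E$ and $wv/(1-v^2)=WI$. Thus the $(t,\phi)$ block of $T-w\,u\otimes u$ is a multiple of $H$, which defines $\mathcal B$ for $X>0$.

The meridional Bianchi identity is $W^{-1}d(WP)=\frac12T^{\mu\nu}dH_{\mu\nu}$. Substitute

$$
\tfrac12H^{\mu\nu}dH_{\mu\nu}=\frac{dW}{W},\qquad -\tfrac12w\,u^\mu u^\nu dH_{\mu\nu}=E\,dU+e^{2U}I\,dA-\tfrac12\psi I\,dX .
$$

This gives (5), which also extends $\mathcal B$ smoothly to the axis.

Now set $b=W\sqrt{\mathcal B}\,(ve_0+e_3)/\sqrt{1-v^2}$. Then $b\otimes b=b^2(H+u\otimes u)$, so $T$ has the form (1). Moreover,

$$
u\wedge b=\sqrt{\mathcal B}\;\partial_t\wedge\partial_\phi. \tag{6}
$$

The two Killing fields commute, have zero divergence and annihilate all coefficients. Hence (6) and $\rho u$ have zero divergence. ∎

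It remains to choose $U$ and $V$ with Kerr values outside the body so that certain inequalities hold, above all $0\le X\mathcal B<P$. This is delicate at the surface, where $P/E\to0$.

**Functions that vanish at the surface.** Let $\sigma$ be smooth, with $\sigma_X,\sigma_Y<0$ on the compact set $\mathcal T=\{X,Y,\sigma\ge0\}$. Define

$$
\mathcal A_n=\sigma^ne^{-1/\sigma}C^\infty(\mathcal T).
$$

Smoothness always includes smooth dependence on the parameters. For a smooth function, membership is a condition only near $\sigma=0$. Every member extends smoothly by zero. Three rules will be used.

First,

$$
d(\sigma^ne^{-1/\sigma}F)=\sigma^{n-2}e^{-1/\sigma}\left[(1+n\sigma)F\,d\sigma+\sigma^2dF\right]. \tag{7}
$$

So derivatives map $\mathcal A_n$ to $\mathcal A_{n-2}$, while the tangential derivative $D=\partial_X-(\sigma_X/\sigma_Y)\partial_Y$ preserves $\mathcal A_n$.

Second, integration from $\sigma=0$ along either coordinate direction maps $\mathcal A_n$ to $\mathcal A_{n+2}$, because

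$$
\int_0^\sigma x^ne^{-1/x}F(x)\,dx=\sigma^{n+2}e^{-1/\sigma}\int_0^\infty\frac{e^{-y}}{(1+\sigma y)^{n+2}}\,F\!\left(\frac{\sigma}{1+\sigma y}\right)dy. \tag{8}
$$

Third, by Taylor's formula, a smooth function changes by an element of $\mathcal A_n$ when its arguments do. Suppose, therefore, that two ordinary differential equations along a coordinate direction have right sides differing by an element of $\mathcal A_n$. By an integrating factor and (8), smooth solutions that agree on $\sigma=0$ differ by an element of $\mathcal A_{n+2}$.

**The seed.** Take $R$ as the unit of length and write $\lambda=M/R$. Let the seed density be $\epsilon_0=\lambda\mu(s)$, where $s=r^2$ and $4\pi\int_0^1\mu r^2dr=1$. The seed metric is

$$
-e^{2\nu}dt^2+e^{2\Lambda}dr^2+r^2(d\theta^2+\sin^2\theta\,d\phi^2).
$$

With primes denoting $d/dr$ and $w_0=\epsilon_0+p_0$, it satisfies

$$
\begin{gathered}
e^{-2\Lambda}=1-\frac{2m}{r},\qquad m=4\pi\int_0^r\epsilon_0r^2dr,\qquad p_0'=-w_0\nu',\\
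\nu'=r\eta,\qquad \eta=e^{2\Lambda}\left(\frac m{r^3}+4\pi p_0\right),\qquad p_0(1)=0,\qquad e^{2\nu(1)}=1-2\lambda .
\end{gathered}
$$

In the variable $s$ these equations are regular on $[0,1]$, so their solution is smooth in $(s,\lambda)$. For (a), take $\mu\propto e^{-1/(1-s)}$ and let $\lambda$ range over a small interval $[0,\lambda_1]$, on which the solution exists by continuity from $\lambda=0$. For (b), $\lambda$ has one fixed value. In both cases $\eta/\lambda$ is smooth and positive.

The seed takes the form (2), with $U=\nu$ and $V=0$, in the orthogonal coordinates

$$
W=re^\nu\sin\theta,\qquad z=\zeta(r)\cos\theta,\qquad \frac{\zeta'}{\zeta}=\frac{e^{2\Lambda}}{r(1+r\nu')},\qquad \zeta(1)=1-\lambda .
$$

Here $\zeta/r$ is a smooth positive function of $s$. Both $se^{2\nu}$ and $\zeta^2$ have positive $s$-derivative. The relation $s=Xe^{-2\nu}+Ys/\zeta^2$ therefore defines a smooth function $s(X,Y)$ with $s_X,s_Y>0$, including at the centre.

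**The exterior.** Let $(\bar r,\bar\theta)$ be Boyer–Lindquist coordinates, with $\Delta=\bar r^2-2\lambda\bar r+a^2$ and $\Sigma=\bar r^2+a^2\cos^2\bar\theta$. The Kerr metric has the form (2) with $X=\Delta\sin^2\bar\theta$, $Y=(\bar r-\lambda)^2\cos^2\bar\theta$ and

$$
\begin{gathered}
e^{2U_K}=1-\frac{2\lambda}{\sqrt S},\qquad S=\frac{\Sigma^2}{\bar r^2},\qquad V_K=\frac{2\lambda a\bar r}{\Delta(\Sigma-2\lambda\bar r)},\\
e^{2\gamma_K}=e^{2\delta_K}=\frac{\Sigma-2\lambda\bar r}{\Delta+(\lambda^2-a^2)\sin^2\bar\theta}.
\end{gathered}
$$

For small $|a|$ these functions are smooth in $(X,Y,\lambda,a)$ near and outside $s=1$. No bound on $a/\lambda$ is needed.

Apply the three rules with $1-s$ in place of $\sigma$. They give $m-\lambda,\ p_0\in\mathcal A_2$. So $\nu$, $\zeta$ and the map $(s,\cos^2\theta)\mapsto(X,Y)$ differ from their Schwarzschild expressions by elements of $\mathcal A_4$. Consequently, as functions of $(X,Y)$,

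$$
S-s\in\mathcal A_4,\qquad \nu-U_K\in\mathcal A_4\qquad\text{at }a=0. \tag{9}
$$

Choose a cutoff $\chi(s)$ that vanishes for $s\le s_0$, equals 1 for $s\ge(1+s_0)/2$, and has derivative $O((1-s_0)^{-1})$. From now on,

$$
\sigma=1-s-\chi\,(S-s).
$$

By (9), $\sigma_X$ and $\sigma_Y$ are negative on $\mathcal T$ if $s_0$ is fixed close to 1 and $|a|$ is small. At $a=0$, the functions $\sigma$ and $1-s$ agree to infinite order at the surface and define the same classes $\mathcal A_n$.

The body will be the smooth ball $\sigma>0$. Its surface is $S=1$, as criterion 1 requires. Near the surface $U_K$ is a function of $\sigma$, so $DU_K=0$ there.

**Lemma 2.** *Let $U-U_K=\sigma^4e^{-1/\sigma}F_1$ and $V-V_K=\sigma^4e^{-1/\sigma}F_2$ near the surface, with $F_1,F_2$ smooth. Let $\gamma,\delta$ solve (3) with $\gamma=\delta=\gamma_K$ on $\sigma=0$. Then $\gamma-\gamma_K$ and $\delta-\gamma_K$ belong to $\mathcal A_4$, and $P\in\mathcal A_2$. Modulo $\mathcal A_2$,*

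$$
4\pi E\equiv(1+6\sigma)e^{-1/\sigma}|\nabla\sigma|^2F_1,\qquad -16\pi I\equiv(1+6\sigma)e^{-1/\sigma}e^{2U}|\nabla\sigma|^2F_2. \tag{10}
$$

*Proof.* The first derivatives of $U$ and $V$ differ from their Kerr values by elements of $\mathcal A_2$. Apply the third rule to the two equations (3) in turn. Then subtract from (4) the same equations for the Kerr metric, in which $P=E=I=0$. Only the second derivatives of $U-U_K$ and $V-V_K$ can fail to lie in $\mathcal A_2$. Two applications of (7) give (10). ∎

**The rotation law.** To first order, put $\Omega=a\Omega_1(r)$, $\omega=a\omega_1(r)$ and $V=aV_1$, where $V_1=\omega_1e^{-4\nu}$. To this order $I=aw_0e^{-2\nu}\Omega_1$, and the last equation of (4) becomes the frame-dragging equation [19]

$$
\omega_1'=-\frac{6e^{\nu+\Lambda}J}{r^4},\qquad J'=\frac{8\pi}{3}r^4w_0e^{\Lambda-\nu}(\Omega_1-\omega_1). \tag{11}
$$

Take $\Omega_1=\Omega_c(1-s)^2$ with $\Omega_c>0$. After $J$ is eliminated, (11) is the radial form of a coercive linear elliptic equation on $\mathbb R^5$. It has a unique regular solution that decays at infinity, and this solution is smooth in $(s,\lambda)$. The maximum principle gives $\omega_1/\lambda>0$, also at $\lambda=0$. Outside the star $\omega_1=2J(1)/r^3$. Choose the smooth positive function $\Omega_c(\lambda)$ so that $J(1)=\lambda$.

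The argument for (9) gives $V_1-\partial_aV_K\in\mathcal A_4$ at $a=0$. Since $w_0\Omega_1\in\mathcal A_2$, the part of (10) linear in $a$ improves this to $V_1-\partial_aV_K\in\mathcal A_6$. The identities

$$
\nu=\chi U_K+\lambda\sigma^4e^{-1/\sigma}f,\qquad V_1=\chi\,\partial_aV_K+\lambda\sigma^6e^{-1/\sigma}\ell\qquad(a=0)
$$

therefore define smooth functions $f,\ell$ of $(X,Y,\lambda)$ on $s\le1$. Division by $\lambda$ is allowed because $\nu$, $V_1$, $U_K$ and $V_K$ vanish at $\lambda=0$. Extend $f$ and $\ell$ smoothly across $s=1$.

**The solution.** The interior metric is (2) with

$$
\boxed{\;U=\chi U_K+\lambda\sigma^4e^{-1/\sigma}\left(f-\kappa a^2X\right),\qquad V=\chi V_K+\lambda a\,\sigma^6e^{-1/\sigma}\ell\;} \tag{12}
$$

Here $\kappa$ is a constant, and $\gamma,\delta$ are found by integrating (3) inward from their Kerr values on $\sigma=0$.

**Lemma 3.** *For a suitable $\kappa$ and all small $|a|$, uniformly in $\lambda$, this metric joins the Kerr exterior in a $C^\infty$ spacetime. It equals the seed at $a=0$, and*

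$$
\begin{gathered}
E=\lambda e^{-1/\sigma}\hat E,\qquad w=\lambda e^{-1/\sigma}\hat w,\qquad I=\lambda a\sigma^2e^{-1/\sigma}\hat I,\qquad \psi=a\sigma^2\hat\psi,\\
P=\lambda^2\sigma^2e^{-1/\sigma}\hat P,\qquad \mathcal B=\lambda a^2\sigma^2e^{-1/\sigma}B,\qquad B=\sigma^2\hat\psi\hat I+\lambda B_1 .
\end{gathered}\tag{13}
$$

*The hatted functions and $B_1$ are smooth on $\mathcal T$ and even in $a$. The hatted functions are positive on $\mathcal T$, and $B_1>0$ on $\sigma=0$.*

*Proof.* At $a=0$ the seed solves the same equations (3) with the same data, so it is the metric obtained. Hence the solution $e^{2\delta}$ of the linear equation stays positive for small $|a|$. On the axis $\gamma_Y=0$ and $\gamma_K=0$, so $\gamma=0$ there. Lemma 2 gives smoothness across the surface, together with $E\in\mathcal A_0$ and $I,P\in\mathcal A_2$.

The functions $\sigma,U,\gamma,\delta$ are even in $a$, and $V$ is odd. At $\lambda=0$ one has $U=V=\gamma=\delta=0$. This gives the factors of $\lambda$ and $a$ in $E$ and $I$. The $Y$ component of (5),

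$$
P_Y=-EU_Y-e^{2U}IA_Y, \tag{14}
$$

gives the factor $\lambda^2$ in $P$.

At $a=0$ one has $E=w_0$, $\partial_aI=w_0e^{-2\nu}\Omega_1$ and $P=\frac12\int_s^1w_0\eta\,ds$. Using (8) for the last, $\hat E$, $\hat I$ and $\hat P$ are positive on $\mathcal T$, including at $\lambda=0$. By compactness they remain positive for small $|a|$. The forms of $E$ and $I$ also give $E>2W|I|$ in the body for $\lambda>0$, which justifies the use of Lemma 1 and yields the statements about $w$ and $\psi$.

Contract (5) with $D$:

$$
\mathcal B=\psi I-2\left(DP+E\,DU+e^{2U}I\,DA\right).
$$

Since $DU_K=0$ near the surface, $DU\in\mathcal A_4$. The bracket therefore belongs to $\mathcal A_2$. It is divisible by $\lambda^2$ and even in $a$, and it vanishes at $a=0$ because the seed is a perfect fluid. This proves (13).

It remains to choose $\kappa$. On the surface, $dU_K/d\sigma=-\lambda/[2(1-2\lambda)]$. Equations (7), (10) and (14) give there

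$$
\hat P=\frac{\hat E}{2(1-2\lambda)}=\frac{|\nabla\sigma|^2\,(f-\kappa a^2X)}{8\pi(1-2\lambda)} .
$$

The norm is that of the Kerr metric, and $|\nabla\sigma|^2=4(1-2\lambda)$ at $a=0$. The term $E\,DU$ contributes nothing to $B_1$ on the surface. The contribution of $I\,DA$ at $a=0$ does not depend on $\kappa$. Since $DX=1$,

$$
B_1=B_1\big|_{\kappa=0}+\frac\kappa\pi\qquad\text{for }\sigma=0,\ a=0 .
$$

Fix $\kappa$ so large that this is positive for every $\lambda$ under consideration. Then take $|a|$ small. ∎

**Proof of part (a).** By compactness there is $\sigma_1>0$ such that $B_1>0$ wherever $\sigma\le\sigma_1$. There $B>0$ for every $\lambda>0$. Where $\sigma\ge\sigma_1$, the term $\sigma^2\hat\psi\hat I$ has a positive lower bound and $B_1$ is bounded. Hence there is $\lambda_2>0$ such that $B>0$ on all of $\mathcal T$ for $0<\lambda\le\lambda_2$ and small $|a|$.

The function $a\sigma e^{-1/(2\sigma)}\sqrt{\lambda B}$ is then a smooth square root of $\mathcal B$, and it extends smoothly by zero. Lemma 1 gives a solution of (1). By (6), its electromagnetic field is smooth and confined to the body.

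Write $p=\lambda^2\sigma^2e^{-1/\sigma}\hat p$ and $\epsilon=\lambda e^{-1/\sigma}\hat\epsilon$, where

$$
\hat p=\hat P-\frac{a^2}{2\lambda}XB,\qquad \hat\epsilon=\hat w-\lambda\sigma^2\hat p .
$$

Suppose that $a^2\le c_0\lambda$. Then $\hat p$ and $\hat\epsilon$ differ from their positive seed values by $O(c_0)$ in $C^1$, uniformly in $\lambda$. Also $b^2/p=O(c_0)$ and $p/\epsilon=O(\lambda)$. Taking $c_0$ and $\lambda_2$ small gives $b^2<2p$ and $0<p<(\Gamma-1)\epsilon$. These are criteria 2 and 3.

Apply (7) to $p$ and $\epsilon$. For the seed, the $X$ and $Y$ components of the square bracket are negative on all of $\mathcal T$, including at $\lambda=0$. Inside, this holds because $\mu$ and $p_0/\lambda^2$ have negative $s$-derivatives. On the surface it holds because $\sigma_X,\sigma_Y<0$. The $C^1$ estimate preserves these signs. Thus $\epsilon$ and $p$ decrease strictly in both $X$ and $Y$, which gives criterion 5.

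Finally,

$$
(1+Z)^2=-g^{tt}=e^{-2U}-e^{2U}XV^2,\qquad \omega=\frac{e^{2U}V}{(1+Z)^2},\qquad \Omega=\frac{e^{2U}\psi}{1-e^{2U}A\psi}.
$$

The smooth functions $-U/\lambda$, $V/(\lambda a)$ and $\hat\psi$ are positive on $\mathcal T$ at $a=0$, hence also for small $|a|$. This gives criterion 4 in the body. Outside, $V_K$ has the sign of $a$ and $(1+Z)^2=1+2\lambda\bar r(\bar r^2+a^2)/(\Sigma\Delta)$.

In the original units, the two conditions used are $M/R\le\lambda_2$ and $a^2\le c_0MR$. So $C=\max(\lambda_2^{-1},c_0^{-1})$ suffices. ∎

## 3 The spherically symmetric limit

As $a\to0$ at fixed $M$ and $R$, the magnetic field disappears and the source tends smoothly to its seed. No exotic matter appears in the limit.

Part (b) runs the other way, starting from a given and possibly very compact seed. Lemma 3 still supplies a family $g_a$, and at $a=0$ it has $B>0$ for $r\ge r_0$, with some $r_0<1$. Deeper inside, $B$ may be negative. The family will be modified there so as to raise $B$ without changing the exterior.

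**Second-order equations.** Let $P_2=(3\cos^2\theta-1)/2$. For radial functions $h,\xi,k$, consider Hartle's metric [19]

$$
\begin{aligned}
g[h,\xi,k,\omega_1]={}&-e^{2\nu}(1+2a^2hP_2)\,dt^2+e^{2\Lambda}(1+2a^2\xi P_2)\,dr^2\\
&+r^2(1+2a^2kP_2)\left[d\theta^2+\sin^2\theta\,(d\phi-a\omega_1dt)^2\right].
\end{aligned}
$$

Let $(\tilde\omega_1,\tilde J,\tilde\Omega_1)$ be another solution of (11), and put

$$
\tilde g_a=g_a+g[h,\xi,k,\tilde\omega_1]-g[0,0,0,\omega_1],\qquad y=h+k,\qquad \beta=\frac{6(\tilde J^2-J^2)}{r^4}.
$$

Use the locally non-rotating orthonormal frame, with $1,2,3$ along $r,\theta,\phi$. Let $\langle\cdot\rangle$ denote the change in the coefficient of $a^2$ on passing from $g_a$ to $\tilde g_a$. That coefficient is a term linear in the second-order metric plus a term quadratic in the first-order metric. The changes can therefore be computed from the two Hartle metrics alone:

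$$
\begin{aligned}
\langle G_{12}\rangle&=-\frac{e^{-\Lambda}}r\left[y'+\left(\nu'-\frac1r\right)h-\left(\nu'+\frac1r\right)\xi\right]\partial_\theta P_2,\\
\langle G_{33}-G_{22}\rangle&=\frac{3\alpha\sin^2\theta}{r^2},\qquad\text{where }\alpha=h+\xi-\beta,\\
\langle G_{11}\rangle&=\frac\beta{r^2}+P_2\left\{2e^{-2\Lambda}\left[\left(\nu'+\frac1r\right)y'-\nu'h'-\left(\frac{2\nu'}r+\frac1{r^2}\right)\xi\right]-\frac{4y+2h+\beta}{r^2}\right\}.
\end{aligned}
$$

When $\langle G_{12}\rangle=0$, the $\theta$ component of the Bianchi identity reads

$$
\partial_\theta\langle G_{22}\rangle+\langle G_{22}-G_{33}\rangle\cot\theta+8\pi w_0h\,\partial_\theta P_2=0 .
$$

So $\langle G_{22}\rangle$ is $-(8\pi w_0h+\alpha/r^2)P_2$ plus a radial function. It follows that $\langle G_{12}\rangle=0$ and that $\langle G_{11}-G_{22}\rangle$ is a radial function $\Pi(r)$, provided

$$
\begin{aligned}
y'&=-2\nu'h+\left(\nu'+\frac1r\right)(\alpha+\beta),\\
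h'&=\tau h-4cy+(\nu'+c)\alpha+(\nu'-c)\beta,
\end{aligned}\tag{15}
$$

where

$$
c=\frac{e^{2\Lambda}}{2r^2\nu'}>0,\qquad \tau=-2\nu'+c\left(8\pi r^2w_0-\frac{4m}r\right).
$$

These are Hartle's quadrupole equations with a general source $\alpha$.

By Lemma 1, $X\mathcal B$ is $T_{22}$ minus the spacelike eigenvalue of the $(t,\phi)$ block of $T$. To second order this equals $T_{22}-T_{33}+a^2w_0r^2e^{-2\nu}(\Omega_1-\omega_1)^2\sin^2\theta$. Hence, by (11), the choice

$$
\alpha=\frac{3e^{-2\Lambda}(\tilde J'^2-J'^2)}{8\pi r^4w_0}-\frac{8\pi}3Nr^4\chi_1(r) \tag{16}
$$

gives

$$
\langle X\mathcal B\rangle=N\chi_1r^2\sin^2\theta. \tag{17}
$$

Here $N$ is a constant, and $\chi_1\ge0$ is a fixed cutoff that equals 1 on $[0,r_0]$ and vanishes near $r=1$. The aim is to solve (15) with $N$ arbitrarily large and with $h,y$ vanishing near the surface.

**Proof of part (b).**

*Step 1: a new rotation law.* Since $J(0)=0$ and $J(1)>0$, there is an interval $[r_2,r_3]\subset(0,1)$ on which $J'>0$. Choose a smooth $\tilde J$ that equals $J$ off this interval and satisfies $\tilde J\ge J$ and $\tilde J'\ge0$ on it. By letting $\tilde J$ rise steeply just after $r_2$, one makes $\int\tilde J'^2dr$ as large as desired, while $\tilde J$ stays uniformly bounded.

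Define $\tilde\omega_1$ and $\tilde\Omega_1$ by (11), with $\tilde\omega_1=\omega_1$ for $r\ge r_3$. Then $\tilde\omega_1\ge\omega_1>0$. Also $\tilde\Omega_1\ge\tilde\omega_1$ on the interval, and $\tilde\Omega_1\ge\Omega_1$ off it. So both angular velocities remain positive in the body.

Fix $r_1<1$ larger than $r_3$ and beyond the support of $\chi_1$.

*Step 2: regularity at the centre.* Near $r=0$ one has $\beta=0$ and $\alpha=-\frac{8\pi}3Nr^4$. For the vector $x=(h/r^2,\,y/r^4)$, system (15) becomes $2s\,x_s=Q(s)x+F(s)$ with smooth coefficients. Writing $\eta_0=\eta(0)$ and using $r\tau\to1$, one finds

$$
Q(0)=-\begin{pmatrix}1&2/\eta_0\\2\eta_0&4\end{pmatrix},\qquad F(0)\propto\begin{pmatrix}1\\2\eta_0\end{pmatrix}.
$$

The eigenvalues of $Q(0)$ are $0$ and $-5$, and $F(0)$ lies in its range. Since no eigenvalue is positive, the standard theory of regular singular points gives a solution smooth in $s$ for each initial vector with $Q(0)x(0)+F(0)=0$.

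So (15) has a regular solution $(h,y)$. The homogeneous system has a regular solution $(h_*,y_*)\sim(r^2,-\eta_0r^4/2)$. The pair $(h_*,-y_*)$ obeys a linear system whose off-diagonal coefficients, $4c$ and $2\nu'$, are positive. Therefore $h_*>0>y_*$ on $(0,1]$.

Put $k=y-h$ and $\xi=\alpha+\beta-h$. For a regular solution, $h/r^2$, $k/r^2$ and $(e^{2\Lambda}\xi-k)/r^4$ are smooth in $s$. Since $r^2P_2$ and $r\,dr$ are smooth in Cartesian coordinates, $\tilde g_a$ is smooth at the centre.

*Step 3: leaving the exterior unchanged.* Let $\Theta=\exp(-\int\tau\,dr)$, which is $O(1/r)$ at the centre. From (15),

$$
\left[\Theta(h_*y-y_*h)\right]'=\Theta_+\alpha+\Theta_-\beta,\qquad \Theta_\pm=\Theta\left[h_*\left(\nu'+\frac1r\right)-y_*(\nu'\pm c)\right].
$$

Step 2 shows that $\Theta_+>0$. Define $N$ by the linear condition

$$
\int_0^{r_1}(\Theta_+\alpha+\Theta_-\beta)\,dr=0. \tag{18}
$$

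Then $(h,y)$ is a constant multiple of $(h_*,y_*)$ for $r\ge r_1$. Subtracting that multiple gives a regular solution that vanishes there.

In (18), the contribution of $\tilde J'^2$ is positive and tends to infinity with $\int\tilde J'^2dr$. The contributions of $J'^2$ and $\beta$ stay bounded. By (16), $N\to+\infty$. Fix $\tilde J$ so that

$$
B\big|_{a=0}+\frac{N\chi_1e^{-2\nu}}{\lambda\sigma^2e^{-1/\sigma}}>0\qquad\text{on }\mathcal T. \tag{19}
$$

*Step 4: removing the radial anisotropy.* The function $\Pi$ vanishes for $r\ge r_1$. Near the centre, $\tilde\omega_1-\omega_1$ is constant. There, by rotational covariance, $\langle G_{11}\rangle$ and $\langle G_{22}+G_{33}\rangle$ are multiples of $P_2$, which gives $\Pi=\alpha/r^2$. Hence $\Pi/s$ is smooth in $s$.

Replacing $e^{-2\Lambda}$ by $e^{-2\Lambda}+a^2s\Phi(s)$ changes the coefficient of $a^2$ in $G_{11}-G_{22}$ by

$$
-s\left[(1+r\nu')\Phi_s+(\nu''+\nu'^2)\Phi\right].
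$$

It does not affect $G_{12}$ or (17). Choose $\Phi$ to cancel $\Pi$, by integrating this regular linear equation inward with $\Phi=0$ for $r\ge r_1$. Add the corresponding smooth term $-a^2e^{4\Lambda}\Phi\,(r\,dr)^2$ to $\tilde g_a$.

Now $\tilde g_a=g_a$ for $r\ge r_1$, and the meridional stress of $\tilde g_a$ is isotropic up to $O(a^3)$.

*Step 5: passing to an exact solution.* Put $\tilde X=\tilde W^2=-\det\tilde H$, so that $\tilde X/X$ is smooth and positive. Let $\Xi$ be the $\tilde q$-gradient of $\tilde X$, divided by $X$. By symmetry, $\tilde q^{Wz}$ is $Wz$ times a smooth function of $(X,Y)$. It follows that $\Xi$ is smooth on the closed quadrant and tangent to $Y=0$. It is a positive multiple of $\partial_X$ when $a=0$ or $r\ge r_1$.

For small $|a|$, every integral curve of $\Xi$ starting in $r\le r_1$ therefore leaves transversally through $r=r_1$. Solve

$$
\Xi\Psi=-\frac{\Xi Y}{2Y},\qquad \Psi=0\ \text{ for }r\ge r_1,
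$$

and put $\tilde z=ze^\Psi$. Then $(\tilde W,\tilde z)$ are orthogonal coordinates. They define a smooth change of Cartesian coordinates, which is the identity for $a=0$ and for $r\ge r_1$.

In these coordinates $\tilde g_a$ has the form (2) and satisfies (3) up to smooth errors of order $a^3$. Keep its $U$ and $V$, and recompute $\gamma$ and $\delta$ from (3) exactly. They change by $O(a^3)$, with all derivatives. They do not change for $r\ge r_1$, because $s_X,s_Y>0$ and the integrations run inward.

Lemma 1 applies to the resulting metric. Near the surface this metric is still $g_a$, and the parities in $a$ are unchanged. So $\mathcal B=\lambda a^2\sigma^2e^{-1/\sigma}B$ with a new smooth function $B$. By (17), the new $B$ at $a=0$ is the left side of (19). Hence $B>0$ on $\mathcal T$ for small $|a|$.

The rest of the proof of (a) now applies with $\lambda$ fixed. The signs of $\omega$ and $\Omega$ come from Step 1. The inequality $p<(\Gamma-1)\epsilon$ is inherited from the seed, since $p/\epsilon$ is continuous on $\mathcal T$ and vanishes on the surface.

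*Step 6: the range of radii.* Let $\lambda<3/8$. The incompressible star of this compactness has $p<\epsilon$, since its central ratio is $(1-\sqrt{1-2\lambda})/(3\sqrt{1-2\lambda}-1)$. Consider the normalized seed profiles

$$
\mu_n\propto\frac{ne^{-1/(1-s)}}{1+ne^{-1/(1-s)}} .
$$

They tend to $3/4\pi$ boundedly, and locally uniformly on $[0,1)$. By Gronwall's inequality, their pressures $p_n$ exist for large $n$ and converge uniformly to that of the incompressible star.

Since $\mu_n$ decreases, the pressure equation gives $p_n\le C_1(1-s)\epsilon_n$, with $C_1$ independent of $n$. So $p_n<\epsilon_n$ in a fixed layer below the surface. In the rest of the star the same inequality holds for large $n$, by uniform convergence. ∎

## 4 Discussion

Table 1 compares the new sources with the two nearest proposals.

| Property | Majidi [3] | Hernández-Pastora and Herrera [6] | This paper |
|---|---|---|---|
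| Matching | Thin shell | Darmois conditions | $C^\infty$ |
| Matter | Anisotropic stress | Anisotropic stress | Ideal gas with a magnetic field |
| Energy conditions | Checked on samples | Inequalities checked on samples | Weak, strong and dominant, proved |
| Spins covered | Sample values | Samples with $a/M\le0.9$ | Every $a/M$ |
| Static limit | Partly exotic | Incompressible fluid | Fluid with decreasing density |

*Table 1: Properties of three interiors for the Kerr metric.*

The role of the magnetic field can be read from (13). To leading order in $M/R$ and $a/R$, one has $b^2=\epsilon\,\Omega^2W^2$, so the magnetic tension cancels the centrifugal force. In a compact star, (16) and (18) express the same balance as a weighted average. Higher multipoles need no separate adjustment, because the Kerr potentials are built into (12).

The result has several limits.

- The constant $C$ and the range of $a$ in part (b) come from compactness arguments and have not been evaluated. The theorem therefore does not decide cases that are both compact and rapidly rotating, such as some of those tabulated in [6].
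- The rotation is differential. The entropy distribution is determined by the construction, so the gas is not assumed barotropic.
- Stability is not claimed. Purely toroidal fields are known to be prone to instability [20].
- The existence of an unmagnetized perfect fluid source is not settled here.

## 5 Conclusion

Every Kerr metric of positive mass, including the extreme and over-extreme ones, is the exact exterior of a smooth ball of magnetized ideal gas. The body has positive principal pressures, satisfies the weak, strong and dominant energy conditions, and reduces to an ordinary static star at zero spin. For $\Gamma=2$, slowly rotating sources of this kind exist at every radius above $8M/3$.
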